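\documentclass[reqno]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\bh}{\mathbf h}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Newt}{Newt}

\begin{document}

\title{Hooley's problem on composite values in several variables}
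\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $f\in\Z[t_1,\ldots,t_r]$ stays absolutely irreducible when its variables are replaced by their $m$th powers, for every $m$, and fix integers $a_1,\ldots,a_r$ of absolute value at least $2$. We prove that $f(a_1^{n_1},\ldots,a_r^{n_r})$ has $\gg\log\log N$ distinct prime factors for all but $O(N^r/(\log N)^c)$ of the exponents in $[1,N]^r$. In particular, almost all numbers $2^n+2^m+1$ are composite. The proof uses two recently announced theorems: the quasi-Riemann hypothesis for number fields and Dickman's law for shifted primes. With the Generalized Riemann Hypothesis in their place, it covers every polynomial that does not factor into monomials and binomials.
\end{abstract}

\maketitle

\section{Introduction and main results}

A nonconstant polynomial takes prime values on a set of integers of density zero. Hooley \cite{Hoo76} took up the same question for exponential sequences: is $2^n+5$ composite for almost all $n$? He obtained a positive answer from the Generalized Riemann Hypothesis (GRH) together with a second hypothesis. J\"arviniemi and Ter\"av\"ainen \cite{JT} replaced the latter by an inequality of Brun--Titchmarsh type, which follows from a pair correlation conjecture. Under these two assumptions they showed that $2^n+5$ almost always has $\gg\log\log n$ prime factors.

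This is the one-dimensional case of the problem of sieving the values of a polynomial on a finitely generated subgroup of a torus. Tori are excluded from the affine sieve of \cite{BGS10,SGS}; heuristic models for them are given in \cite[Appendix A]{SGS} and \cite{KL}. The simplest two-dimensional example is $2^n+2^m+1$. These numbers are as sparse as the Markoff numbers, almost all of which are composite by a theorem of Bourgain, Gamburd and Sarnak \cite{BGS16}. There is a literature on the primes that divide \emph{some} integer with few nonzero digits \cite{Ska,Shp,Els}. To our knowledge, however, it has not been shown that almost all numbers $2^n+2^m+1$ are composite, even under GRH.

We write $\bt=(t_1,\ldots,t_r)$ and multiply tuples coordinatewise, so that $\bt^m=(t_1^m,\ldots,t_r^m)$. Our hypothesis on $f$ is the analogue for hypersurfaces of Zannier's pull-back condition \cite{Zan}:
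\begin{itemize}
\item[(PB)] $f(\bt^m)$ is irreducible in $\overline\Q[\bt]$ for all integers $m\geq1$.
\end{itemize}
Given $\gamma_1,\ldots,\gamma_s\in(\Q^\times)^r$, with $\gamma_j=(\gamma_{1j},\ldots,\gamma_{rj})$, put $\gamma(\bn)=\gamma_1^{n_1}\cdots\gamma_s^{n_s}$ for $\bn\in\Z^s$. For $y\in\Q$, let $\omega_N(y)$ be the number of primes $p\leq N$ that divide the numerator of $y$. We wish to bound
\begin{equation}\label{eq:count}
\cN_c(f,\gamma;N)=\#\{\bn\in([1,N]\cap\Z)^s\mid \omega_N(f(\gamma(\bn)))\leq c\log\log N\}.
\end{equation}

\begin{theorem}\label{t:main}
Let $f\in\Z[\bt]$ satisfy \emph{(PB)}, and let $\gamma_1,\ldots,\gamma_s\in(\Q^\times)^r$ be such that the matrix $(\log|\gamma_{ij}|)$ has rank $r$. Then there is $c>0$ such that, for $N\geq3$,
\begin{equation}\label{eq:main}
\cN_c(f,\gamma;N)\ll\frac{N^s}{(\log N)^c}.
\end{equation}
\end{theorem}

The rank condition holds for $\gamma(\bn)=(a_1^{n_1},\ldots,a_r^{n_r})$ with $a_i\in\Z\smallsetminus\{0,\pm1\}$; the $a_i$ need not be multiplicatively independent, or even distinct. If $r\geq2$ and $b_0\cdots b_r\neq0$, then $b_0+b_1t_1+\cdots+b_rt_r$ satisfies (PB), because its pull-backs define smooth projective hypersurfaces of positive dimension. This gives:

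\begin{corollary}\label{c:sums}
Let $r\geq2$, let $a_1,\ldots,a_r\in\Z\smallsetminus\{0,\pm1\}$ and let $b_0,\ldots,b_r\in\Z\smallsetminus\{0\}$. There is $c>0$ such that
\[
|b_0+b_1a_1^{n_1}+\cdots+b_ra_r^{n_r}|
\]
is prime for only $O(N^r/(\log N)^c)$ of the $\bn\in([1,N]\cap\Z)^r$. In particular, for each fixed $k\geq3$, almost all odd integers with exactly $k$ nonzero binary digits are composite.
\end{corollary}

Theorem~\ref{t:main} does not assume GRH. It does rely on two theorems that we cite from 2026 preprints, \cite{Liu} and \cite{OAIb}. They are stated in Section~\ref{s:method} and serve only to produce a suitable set of primes. GRH produces such primes too, and over any number field. This leads to a result that is independent of the two preprints and does not require (PB). For $y$ in a number field $K$, let $\omega_N(y)$ count the rational primes $p\leq N$ that are the norm of a prime $\fp$ of $K$ with $v_\fp(y)>0$, and define $\cN_c$ by \eqref{eq:count}.

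\begin{theorem}\label{t:GRH}
Assume GRH. Let $K$ be a number field, and let $f\in K[\bt]$ have an irreducible factor over $\overline K$ with at least three terms. Let $a_1,\ldots,a_r\in\cO_K$ be neither zero nor roots of unity, and put $\gamma(\bn)=(a_1^{n_1},\ldots,a_r^{n_r})$. Then \eqref{eq:main} holds, with $s=r$, for some $c>0$.
\end{theorem}

For example, $t_1+(t_2+1)^2$ is covered by Theorem~\ref{t:GRH} although it fails (PB). The polynomials left out are the products of monomials and binomials over $\overline K$, whose zero sets are unions of cosets of subtori. Every polynomial in one variable is of this kind, so we do not solve Hooley's original problem on $2^n+5$. The reason for the dichotomy is explained in the next section.

\section{Method of Proof}\label{s:method}

Both theorems are consequences of a single sieve estimate. Let $K$ be a number field and let $\gamma_1,\ldots,\gamma_s\in(K^\times)^r$. Consider the following bounded index condition.
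\begin{itemize}
\item[(BI)] There are $I\geq1$ and a set $\cP$ of rational primes of positive lower density with the following property. Each $p\in\cP$ is the norm of a prime $\fp$ of $K$ at which all $\gamma_{ij}$ are units, and the reductions of $\gamma_1,\ldots,\gamma_s$ modulo $\fp$ generate a subgroup $\Gamma_p$ of index at most $I$ in $T_p=(\F_p^\times)^r$.
\end{itemize}

\begin{theorem}\label{t:sieve}
If $f\in\cO_K[\bt]$ satisfies \emph{(PB)} and $\gamma_1,\ldots,\gamma_s$ satisfy \emph{(BI)}, then \eqref{eq:main} holds for some $c>0$.
\end{theorem}

The proof of Theorem~\ref{t:sieve} uses only classical tools. To verify (BI) in the setting of Theorem~\ref{t:main}, we use two recent results. The first is contained in the main theorem of Liu \cite{Liu}, which extends \cite{OAIa} and work of Cureton and Thorner: for every number field $L$,
\begin{equation}\label{eq:QRH}
\zeta_L(z)\neq0\qquad\text{when }\operatorname{Re}z>7/8,\ z\neq1.
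\end{equation}
Any constant less than $1$ and independent of $L$ would do in place of $7/8$. The second is \cite[Theorem 1.1]{OAIb}, in the special case recorded after its statement: for fixed $0<\beta\leq1$,
\begin{equation}\label{eq:smooth}
\#\{p\leq x\mid p-1\text{ has no prime factor}>x^\beta\}\sim\rho(1/\beta)\,\pi(x),
\end{equation}
where $\rho$ is Dickman's function, which is positive. For Theorem~\ref{t:GRH} we use instead the following consequence of GRH, from \cite{EM,Jar}; see also \cite[\S2]{BGM}. If $b\in\cO_L$ is neither zero nor a root of unity, then
\begin{equation}\label{eq:EM}
\lim_{I\to\infty}\liminf_{x\to\infty}\frac{\#\{\fp\subset\cO_L\mid \mathrm N\fp=p\leq x\text{ is prime},\ \operatorname{ord}_\fp(b)\geq(p-1)/I\}}{\pi(x)}=1.
\end{equation}

We turn to the sieve. Let $\cA_p$ be the event that $f(\gamma(\bn))\equiv0\pmod\fp$. It depends on $\bn$ modulo $p-1$, so different primes do not give independent events. Bary-Soroker, Garzoni and Matei \cite{BGM} deal with such a dependence in Hilbert's irreducibility theorem. They condition on $\bn$ modulo the common part of the moduli, and use the pull-back condition to retain equidistribution on cosets of subgroups of small index. We use this device in Lemma~\ref{l:one} and for the pairs of primes with $g=(p-1,q-1)$ small. Two difficulties remain.
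\begin{enumerate}
\item The event $\cA_p$ has probability about $1/p$, so we need $\sum1/p$ to diverge. We therefore cannot thin out the primes until every $g$ is small; cf.\ \cite[\S3]{JT}.
\item When $g$ is large, conditioning on $\bn$ modulo $g$ confines $\gamma(\bn)$ to a coset too small for any equidistribution. Most such cosets may contain no zero of $f$ at all.
\end{enumerate}

For large $g$ we settle for an upper bound. Write $p-1=kg$ and $q-1=k'g$. The Cauchy--Schwarz inequality separates $p$ from $q$. It leaves us with the probability that $\by$ and $\bh\by$ are both zeros of $f$ modulo $p$, where $\by$ is a random element of $\Gamma_p$ and $\bh$ is a random $g$th power in $\Gamma_p$, so that $\bh^k=1$. This is a condition of codimension two on $\by$, unless $\bh$ stabilizes the hypersurface. The stabilizer has codimension at least two in the torus, so it contains $\bh$ with probability $O(k^{-2})$. The main term in the resulting bound for $\Prob(\cA_p\cap\cA_q)$ is $g^{-1}(kk')^{-3/2}$, which is summable over $k$ and $k'$; see Lemmas~\ref{l:square} and~\ref{l:range}. For a binomial the stabilizer has codimension one, and the same computation gives only $g^{-1}(kk')^{-1}$. These are the pairs for which \cite{JT} needs its additional hypothesis.

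Our estimates are uniform when $\bn$ is restricted to a residue class. In Section~\ref{s:proof} this allows us to multiply weights attached to widely separated ranges of primes, as in the Brun--Hooley sieve \cite{FH}, and to save a power of $\log N$.

\section*{Notation List}
\begin{list}{}{\setlength{\labelwidth}{2.4cm}\setlength{\leftmargin}{2.7cm}\renewcommand{\makelabel}[1]{#1\hfil}}
\item[{$(a,b)$, $[a,b]$}] greatest common divisor and least common multiple.
\item[$\cA_p$] the set of exponents defined in \eqref{eq:Ap}.
\item[$\Newt(F)$] the Newton polytope of $F$.
\item[$p,q,\ell$] rational primes.
\item[$\Prob$, $\E$] density of a periodic subset of $\Z^s$, mean of a periodic function on $\Z^s$.
\item[$T_p$, $\Gamma_p$] the groups in (BI); $T_p^m$ and $\Gamma_p^m$ are their subgroups of $m$th powers.
\item[$\mu_m$] the group of $m$th roots of unity.
\item[$\sigma(m)$] $\sum_{e\mid m}e^{-1/4}$; note that $\sigma([a,b])\leq\sigma(a)\sigma(b)$.
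\item[$\chi_\bu(\bt)$] the monomial $t_1^{u_1}\cdots t_r^{u_r}$, for $\bu\in\Z^r$.
\end{list}
The lower density of a set of primes $\cP$ is $\liminf\#\{p\in\cP\mid p\leq x\}/\pi(x)$. Implied constants may depend on $K$, $f$, the $\gamma_j$, $I$ and $\cP$.

\section{Preliminary lemmas}

Let $F$ be a polynomial with $\dim\Newt(F)\geq2$. Choose linearly independent vectors $\bu,\bv\in\Z^r$, each a difference of two vertices of $\Newt(F)$. Let $\Delta\geq1$ be the absolute value of a nonzero $2\times2$ minor of the matrix with columns $\bu,\bv$. Projecting to the two coordinates of this minor shows that, for every $\nu\geq1$,
\begin{equation}\label{eq:uv}
\bu\text{ and }\bv\text{ generate a subgroup of }(\Z/\nu\Z)^r\text{ of order at least }\nu^2/\Delta.
\end{equation}
The first lemma is a form of the factorization theorem of Ritt \cite{Rit} and Gourin \cite{Gou}. We include a proof because we need it uniformly in the characteristic.

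\begin{lemma}\label{l:ritt}
Let $\Omega$ be an algebraically closed field and let $F\in\Omega[\bt]$ be irreducible with $\dim\Newt(F)\geq2$. For $m\geq1$ invertible in $\Omega$, let $\nu(m)$ be the number of irreducible factors of $F(\bt^m)$. Then $\nu(m)\leq\Delta$. If $\nu(m)>1$, then $\nu(\ell)>1$ for some prime $\ell\leq\Delta$ dividing $m$.
\end{lemma}

\begin{proof}
Let $V$ be the zero set of $F$ in $(\Omega^\times)^r$ and let $W$ be its preimage under $\bt\mapsto\bt^m$. This map is \'etale and no $t_i$ divides $F(\bt^m)$. So $F(\bt^m)$ is squarefree, and its irreducible factors correspond to the components of $W$. The quotient of $W$ by $\mu_m^r$ is the irreducible variety $V$, hence $\mu_m^r$ permutes these components transitively.

Let $F_1$ be one of the factors and let $H\leq\mu_m^r$ be the stabilizer of its zero set. Then $H$ has index $\nu=\nu(m)$. Up to scalars, each factor is $F_1(\zeta\bt)$ for some $\zeta\in\mu_m^r$. Thus all factors have the same Newton polytope, and $\Newt(F_1)=\frac m\nu\Newt(F)$. Each element of $H$ multiplies $F_1$ by a scalar, so $\chi_\bw$ is trivial on $H$ whenever $\bw$ is a difference of exponents of $F_1$. This applies to $\frac m\nu\bu$ and $\frac m\nu\bv$. Exactly $\nu$ characters of $\mu_m^r$ are trivial on $H$, so these two vectors generate a subgroup of $(\Z/m\Z)^r$ of order at most $\nu$. Dividing by $m$ identifies it with the subgroup of $(\Q/\Z)^r$ generated by $\bu/\nu$ and $\bv/\nu$. By \eqref{eq:uv} we get $\nu^2/\Delta\leq\nu$, that is, $\nu\leq\Delta$.

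If $\nu>1$, choose a subgroup $H'\supseteq H$ of prime index $\ell$ in $\mu_m^r$. Then $\ell\leq\Delta$, $\ell\mid m$ and $H'\supseteq\mu_{m/\ell}^r$. As $H'$ is not transitive on the components of $W$, neither is $\mu_{m/\ell}^r$. By the first paragraph, it would be transitive if $F(\bt^\ell)$ were irreducible.
\end{proof}

\begin{lemma}\label{l:PB}
\begin{enumerate}
\item[(a)] If $F\in\overline\Q[\bt]$ is irreducible and has at least three terms, then for some $m\geq1$ the polynomial $F(\bt^m)$ has a factor satisfying \emph{(PB)}.
\item[(b)] If $f\in\cO_K[\bt]$ satisfies \emph{(PB)}, then $\dim\Newt(f)\geq2$. Moreover, for all but finitely many primes $\fp$, reduction modulo $\fp$ preserves $\Newt(f)$, and $f(\bt^m)$ is absolutely irreducible modulo $\fp$ for every $m\geq1$ prime to $\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
A polynomial whose Newton polytope has dimension at most one is a monomial times a polynomial in a single $\chi_\bw$. If it is irreducible over $\overline\Q$, it therefore has at most two terms. So Lemma~\ref{l:ritt} applies in (a), and we may choose $m$ with $\nu(m)$ maximal. Since $\nu(mm')\leq\nu(m)$ for all $m'$, every irreducible factor of $F(\bt^m)$ satisfies (PB).

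If $f$ has at most two terms, then $f(\bt^2)$ is not irreducible over $\overline\Q$. This proves the first assertion of (b). By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ}, the finitely many polynomials $f(\bt^m)$ with $m\leq\Delta$ are absolutely irreducible modulo all but finitely many $\fp$. Discard also the primes dividing a nonzero coefficient of $f$, and apply Lemma~\ref{l:ritt} to the reduction of $f$.
\end{proof}

The next two lemmas establish (BI) in the setting of Theorem~\ref{t:main}. As in Hooley's work on Artin's conjecture \cite{Hoo67}, prime factors of the index are detected by splitting in Kummer fields. The recent lower bounds of order $x/(\log x)^2$ for primes with prescribed primitive roots (see \cite{OAIc}) would not be enough for us, as they do not force $\sum1/p$ to diverge.

\begin{lemma}\label{l:split}
Let $L/\Q$ be a Galois extension of degree $n$ and discriminant $D$. For $x\geq2$, the number of primes $p\leq x$ that split completely in $L$ is
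\[
\ll\frac{x}{n\log x}+x^{9/10}\Big(1+\frac{\log|D|}{n}\Big),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $9/10\leq\operatorname{Re}z\leq2$ and put $\mathcal L=\log|D|+n\log(|\operatorname{Im}z|+2)$. By \cite[Lemmas 5.4 and 5.6]{LO}, there are $O(\mathcal L)$ nontrivial zeros $z_0$ of $\zeta_L$ with $|\operatorname{Im}(z-z_0)|\leq1$, and
\[
\frac{\zeta_L'}{\zeta_L}(z)+\frac1{z-1}=\sum_{z_0}\frac1{z-z_0}+O(\mathcal L),
\]
where the sum runs over these zeros. By \eqref{eq:QRH} the right side is $O(\mathcal L)$. Moving the line of integration to $\operatorname{Re}z=9/10$, we obtain
\[
\sum_{\mathfrak a}\Lambda(\mathfrak a)\exp\Big(-\frac{\mathrm N\mathfrak a}{x}\Big)=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_L'}{\zeta_L}(z)\Gamma(z)x^z\,dz=x+O\big(x^{9/10}(\log|D|+n)\big).
\]
Each completely split prime in $(\sqrt x,x]$ contributes $\gg n\log x$ to the left side, and there are at most $\sqrt x$ smaller primes.
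\end{proof}

\begin{lemma}\label{l:BI}
If $\gamma_1,\ldots,\gamma_s\in(\Q^\times)^r$ and $(\log|\gamma_{ij}|)$ has rank $r$, then \emph{(BI)} holds.
\end{lemma}

\begin{proof}
We may assume that $\det(\log|\gamma_{ij}|)_{i,j\leq r}\neq0$. Write $\gamma_{ij}=\pm\prod_{k=1}^e b_k^{c_{ijk}}$ with distinct primes $b_1,\ldots,b_e$; we consider only primes $p$ different from these. The homogeneous polynomial
\[
R(y_1,\ldots,y_e)=\det\Big(\sum_k c_{ijk}y_k\Big)_{i,j\leq r}
\]
is nonzero, because it does not vanish at $(\log b_1,\ldots,\log b_e)$.

Let $\ell$ be an odd prime with $R\not\equiv0\pmod\ell$, and suppose that $\ell$ divides $[T_p:\Gamma_p]$. Then $\ell\mid p-1$. Choose a surjective homomorphism $\lambda\colon\F_p^\times\to\F_\ell$ and put $\by=(\lambda(b_1),\ldots,\lambda(b_e))$. Since $\lambda(-1)=0$ and $\Gamma_p$ does not surject onto $T_p/T_p^\ell$, we have $R(\by)=0$.

The polynomial $R$ has at most $r\ell^{e-1}$ zeros in $\F_\ell^e$, so its zero set is the union of $\{0\}$ and $O(\ell^{e-2})$ lines through the origin. Let $Y$ be one of these subspaces. If $\by\in Y$, then $\prod_kb_k^{w_k}$ is an $\ell$th power modulo $p$ for every $\bw\in\Z^e$ orthogonal to $Y$ modulo $\ell$. Hence $p$ splits completely in the field $L_Y$ generated by $\mu_\ell$ and the $\ell$th roots of these numbers. Taking norms shows that a rational number which is an $\ell$th power in $\Q(\mu_\ell)$ is an $\ell$th power in $\Q$. By Kummer theory, $L_Y$ therefore has degree $n=(\ell-1)\ell^{e-\dim Y}$. It is Galois and unramified outside $\ell b_1\cdots b_e$, so its discriminant satisfies $\log|D|\ll n\log\ell$ by \cite[Proposition 6]{Ser}. Summing Lemma~\ref{l:split} over $Y$ gives
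\begin{equation}\label{eq:ell}
\#\{p\leq x\mid \ell\text{ divides }[T_p:\Gamma_p]\}\ll\frac{x}{\ell^2\log x}+\ell^ex^{9/10}.
\end{equation}

Put $\beta=1/(20(e+1))$ and $\delta=\rho(1/\beta)$. For large $\ell_0$, the sum of \eqref{eq:ell} over $\ell_0<\ell\leq x^\beta$ is $O(\pi(x)/\ell_0+x^{19/20})$. Fix $\ell_0$ so that this is at most $\delta\pi(x)/3$ for large $x$. Then fix $j$ so that the primes $p$ with $\ell^j\mid p-1$ for some $\ell\leq\ell_0$ have density at most $\delta/3$. Removing both sets from the primes counted in \eqref{eq:smooth} leaves at least $(\delta/3-o(1))\pi(x)$ primes $p\leq x$. For each of them, $[T_p:\Gamma_p]$ divides $(p-1)^r$ and has no prime factor above $\ell_0$. It is thus at most $\prod_{\ell\leq\ell_0}\ell^{jr}$, which does not depend on $x$.
\end{proof}

We also need two routine facts about shifted primes.

\begin{lemma}\label{l:sigma}
If $\cP$ has positive lower density, then so does $\{p\in\cP\mid\sigma(p-1)\leq B\}$ for all large $B$.
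\end{lemma}

\begin{proof}
Use the Brun--Titchmarsh inequality for moduli up to $\sqrt x$ and the trivial bound for the others:
\[
\sum_{p\leq x}\sigma(p-1)\ll\sum_{e\leq\sqrt x}\frac{x}{e^{1/4}\varphi(e)\log x}+\sum_{e>\sqrt x}\frac{x}{e^{5/4}}\ll\pi(x).
\]
Hence the primes with $\sigma(p-1)>B$ have upper density $O(1/B)$.
\end{proof}

\begin{lemma}\label{l:twins}
For distinct positive integers $k,k'$ and $y>1$, the sum of $1/g$ over the integers $g>y$ for which $kg+1$ and $k'g+1$ are both prime is $O((kk')^{1/4}/\log y)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $D=kk'|k-k'|\leq(kk')^2$. By Brun's sieve \cite[Theorem 2.3]{HR}, for $j\geq1$ the number of such $g\leq2^j$ is $\ll(D/\varphi(D))^2\,2^j/j^2$, uniformly in $k$ and $k'$. Now use $(D/\varphi(D))^2\ll D^{1/8}$ and sum over dyadic intervals.
\end{proof}

\section{Reduction Lemmas}\label{s:reduction}

Throughout this section $f$ and $\gamma_1,\ldots,\gamma_s$ are as in Theorem~\ref{t:sieve}. Let $d=\deg f$, and let $\bu,\bv,\Delta$ be attached to $\Newt(f)$ as in \eqref{eq:uv}. For each $p\in\cP$ we fix a prime $\fp$ as in (BI). After shrinking $\cP$, we may assume that the conclusions of Lemma~\ref{l:PB}(b) hold for all these primes and, by Lemma~\ref{l:sigma}, that $\sigma(p-1)\leq B$ for all $p\in\cP$. Put
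\begin{equation}\label{eq:Ap}
V_p=\{\by\in T_p\mid f(\by)=0\},\qquad\cA_p=\{\bn\in\Z^s\mid\gamma(\bn)\bmod\fp\in V_p\}.
\end{equation}
If $\bn$ is conditioned to lie in a residue class modulo $M$, then $\gamma(\bn)\bmod\fp$ is uniformly distributed on a coset of $\Gamma_p^M$.

We use two estimates from \cite[Theorem 5.2 and Lemma 2.2]{CM}. An absolutely irreducible polynomial in $\F_p[\bt]$ of degree $\delta$ has
\begin{equation}\label{eq:LW}
p^{r-1}+O\big(\delta^2p^{r-3/2}+\delta^{13/3}p^{r-2}\big)
\end{equation}
zeros in $\F_p^r$, with an absolute implied constant. Two coprime polynomials of degree at most $\delta$ have at most $\delta^2p^{r-2}$ common zeros in $\F_p^r$.

\subsection{One prime}

\begin{lemma}\label{l:one}
For $p\in\cP$, $M\geq1$ and $\bn_0\in\Z^s$,
\[
\Prob(\cA_p\mid\bn\equiv\bn_0\bmod M)=\frac1p\big(1+O(M^5p^{-1/2})\big).
\]
\end{lemma}

\begin{proof}
Let $i=[T_p:\Gamma_p]$ and $m=(iM,p-1)\leq IM$. Then $T_p^m=T_p^{iM}\subseteq\Gamma_p^M$, so it is enough to estimate the proportion of a coset $\bw T_p^m$ that lies in $V_p$. This proportion is
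\[
(p-1)^{-r}\,\#\{\by\in T_p\mid f(\bw\by^m)=0\}.
\]
Over $\overline{\F}_p$, the polynomial $f(\bw\bt^m)$ is obtained from $f(\bt^m)$ by rescaling the variables. It is therefore absolutely irreducible, of degree $md$. It is not divisible by any $t_i$, so at most $rmd\,p^{r-2}$ of its zeros lie on the coordinate hyperplanes. The claim now follows from \eqref{eq:LW}.
\end{proof}

For $G\geq1$, let $\phi_{p,G}(\bn)$ be the conditional probability of $\cA_p$ given the residue class of $\bn$ modulo $G$. Lemma~\ref{l:one} evaluates $\phi_{p,G}$ when $G$ is small. The next lemma bounds its mean square, and remains useful when $G$ is as large as $p$.

\begin{lemma}\label{l:square}
Let $p\in\cP$ and write $p-1=kg$ with positive integers $k,g$. Let $M\leq p^{1/10}$, $G=[M,g]$ and $\bn_0\in\Z^s$. Then
\[
\E\big(\phi_{p,G}^2\mid\bn\equiv\bn_0\bmod M\big)\ll\frac{(k,M)^2}{k^2p}+\frac{M^r}{p^2}.
\]
\end{lemma}

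\begin{proof}
The left side is the probability that both $\bn$ and $\bn+G\bn'$ lie in $\cA_p$, where $\bn$ is uniform in its class modulo $M$, and $\bn'$ is uniform and independent of $\bn$. In other words, it equals
\[
\Prob(\by\in V_p\text{ and }\bh\by\in V_p),
\]
where $\by$ is uniform on a coset of $\Gamma_p^M$, and $\bh$ is uniform on $\Gamma_p^G$ and independent of $\by$. Call $\bh$ exceptional if $\chi_\bu(\bh)=\chi_\bv(\bh)=1$.

We have $T_p^G=\mu_\kappa^r$ with $\kappa=(p-1)/(G,p-1)$. Since $(G,p-1)$ divides $(Mg,kg)=g(k,M)$, we get $\kappa\geq k/(k,M)$. By \eqref{eq:uv}, the exceptional elements of $\mu_\kappa^r$ form a subgroup of index at least $\kappa^2/\Delta$. On the other hand, $\Gamma_p^G$ has index at most $I$ in $\mu_\kappa^r$. So $\bh$ is exceptional with probability at most $I\Delta/\kappa^2$. Lemma~\ref{l:one} gives $\Prob(\by\in V_p)\ll1/p$, and hence the exceptional $\bh$ contribute $O((k,M)^2/(k^2p))$.

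Now fix a non-exceptional $\bh$. The substitution $\bt\mapsto\bh\bt$ multiplies two of the terms of $f$ by different scalars, so $f(\bt)$ and $f(\bh\bt)$ are not proportional in $\F_p[\bt]$. Both are absolutely irreducible. They are therefore coprime, and have at most $d^2p^{r-2}$ common zeros. The coset on which $\by$ is distributed has at least $(p-1)^r/(IM^r)$ elements, so $\by$ is a common zero with probability $O(M^r/p^2)$.
\end{proof}

\subsection{A range of primes}
For $x\geq3$ put
\[
X(x)=\sum_{\substack{p\in\cP\\x<p\leq x^2}}\mathbf 1_{\cA_p},\qquad S(x)=\sum_{\substack{p\in\cP\\x<p\leq x^2}}\frac1p.
\]
Since $\cP$ has positive lower density and $\log2<1$, partial summation and Mertens' theorem give a constant $S_0>0$ with
\begin{equation}\label{eq:S}
S_0\leq S(x)\leq1\qquad\text{for all large }x.
\end{equation}

\begin{lemma}\label{l:range}
Let $x\geq3$, $M\leq x^{1/(100r)}$ and $\bn_0\in\Z^s$. Write $X=X(x)$ and $S=S(x)$. Then
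\begin{align*}
\E(X\mid\bn\equiv\bn_0\bmod M)&=S+O\Big(\frac1{\log x}\Big),\\
\E(X^2\mid\bn\equiv\bn_0\bmod M)&=S+S^2+O\Big(\frac{\sigma(M)^2}{\log x}\Big).
\end{align*}
\end{lemma}

\begin{proof}
All probabilities in this proof are conditional on $\bn\equiv\bn_0\bmod M$. The first estimate is immediate from Lemma~\ref{l:one}. It also accounts for the diagonal terms of $X^2$, so it remains to sum $\Prob(\cA_p\cap\cA_q)$ over distinct $p,q\in\cP\cap(x,x^2]$.

For such a pair let $g=(p-1,q-1)$ and $G=[M,g]$. The greatest common divisor of $[G,p-1]$ and $[G,q-1]$ is $G$. By the Chinese remainder theorem, the residues of $\bn$ modulo $p-1$ and modulo $q-1$ are independent once $\bn$ is fixed modulo $G$. Thus
\begin{equation}\label{eq:pair}
\Prob(\cA_p\cap\cA_q)=\E(\phi_{p,G}\,\phi_{q,G}).
\end{equation}

Suppose first that $g\leq x^{1/40}$. Then $G\leq x^{1/20}$, and Lemma~\ref{l:one} shows that \eqref{eq:pair} equals $(1+O(x^{-1/4}))/(pq)$. The sum of $1/(pq)$ over all other pairs, including those with $p=q$, is at most
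\[
\sum_{g>x^{1/40}}\Big(\sum_{k\leq x^2}\frac1{kg}\Big)^2\ll x^{-1/40}(\log x)^2.
\]
The pairs with $g\leq x^{1/40}$ therefore contribute $S^2+O(1/\log x)$.

Suppose next that $g>x^{1/40}$. Write $p=kg+1$ and $q=k'g+1$, so that $k\neq k'$ and $k,k'\leq x^2$. Put $\alpha_k=(k,M)k^{-3/2}$. Applying the Cauchy--Schwarz inequality and Lemma~\ref{l:square} to \eqref{eq:pair}, we find
\begin{equation}\label{eq:large}
\Prob(\cA_p\cap\cA_q)\ll\Big(\frac{\alpha_k}{g^{1/2}}+\frac{M^{r/2}}{kg}\Big)\Big(\frac{\alpha_{k'}}{g^{1/2}}+\frac{M^{r/2}}{k'g}\Big).
\end{equation}
Observe that
\[
\sum_{k\geq1}\alpha_kk^{1/4}\leq\sum_{e\mid M}e\sum_{j\geq1}(ej)^{-5/4}\ll\sigma(M).
\]
We expand \eqref{eq:large} and sum over $g$, $k$ and $k'$. By Lemma~\ref{l:twins}, the terms $\alpha_k\alpha_{k'}/g$ contribute
\[
\ll\frac1{\log x}\sum_{k,k'}\alpha_k\alpha_{k'}(kk')^{1/4}\ll\frac{\sigma(M)^2}{\log x}.
\]
In the other terms we drop the primality conditions. They contribute
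\[
\ll\sigma(M)M^{r/2}x^{-1/80}\log x+M^rx^{-1/40}(\log x)^2,
\]
which is $O(\sigma(M)^2/\log x)$ because $M^r\leq x^{1/100}$.
\end{proof}

\section{Proofs of the theorems}\label{s:proof}

\subsection{Proof of Theorem~\ref{t:sieve}}
We keep the conventions of Section~\ref{s:reduction}. Let $A\geq800r$ be a constant, large enough for \eqref{eq:S} to hold when $x\geq\exp(A)$; one more condition on $A$ is imposed below. For $j\geq1$ put
\[
x_j=\exp(A^j),\qquad X_j=X(x_j),\qquad S_j=S(x_j).
\]
The ranges $(x_j,x_j^2]$ are disjoint. Define
\[
w_j=1-\frac{X_j}2+\frac{X_j^2}8=\frac12+\frac{(X_j-2)^2}8,\qquad w_j^+=1+\frac{X_j}2+\frac{X_j^2}8,
\]
and let $W_j=w_1\cdots w_j$ and $W_j^+=w_1^+\cdots w_j^+$, with $W_0=W_0^+=1$. We always have $w_j\geq1/2$, and $w_j=1$ when $X_j=0$.

Multiplying out, without collecting terms, gives
\[
W_j=\sum_\iota c_\iota\mathbf 1_{E_\iota},\qquad W_j^+=\sum_\iota|c_\iota|\mathbf 1_{E_\iota}.
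\]
Here each $E_\iota$ is an intersection of events $\cA_p$, with at most two primes from each of the first $j$ ranges. It is a union of residue classes modulo $M_\iota$, the least common multiple of the corresponding numbers $p-1$. Since $\prod_{i\leq j}x_i^4\leq x_j^8$, we have for $j\geq1$
\begin{equation}\label{eq:terms}
M_\iota\leq x_j^8\leq x_{j+1}^{1/(100r)},\qquad\sigma(M_\iota)\leq B^{2j},\qquad\sum_\iota|c_\iota|\leq x_j^8.
\end{equation}

Let $j\geq1$ and let $E_\iota$ be an event in the expansion of $W_{j-1}$; for $j=1$ it is all of $\Z^s$ and $M_\iota=1$. By \eqref{eq:terms}, Lemma~\ref{l:range} applies with $x=x_j$ to every class modulo $M_\iota$, and its error terms are $O(B^{4j}A^{-j})$. We take $A$ so large that they are at most $8^{-j}$ in absolute value, for all $j\geq1$. Summing over the classes contained in $E_\iota$, we get
\[
\big|\E(\mathbf 1_{E_\iota}w_j)-\theta_j\Prob(E_\iota)\big|\leq8^{-j}\Prob(E_\iota),\qquad\E(\mathbf 1_{E_\iota}w_j^+)\leq2\Prob(E_\iota),
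\]
where, by \eqref{eq:S},
\[
\theta_j=1-\frac{S_j}2+\frac{S_j+S_j^2}8\leq\theta:=1-\frac{S_0}4.
\]
The second inequality gives $\E(W_j^+)\leq2^j$ by induction. Since $W_{j-1}\geq0$, the first then gives
\[
\E(W_j)\leq\theta_j\E(W_{j-1})+8^{-j}\E(W_{j-1}^+)\leq\theta\,\E(W_{j-1})+4^{-j}.
\]
As $\theta\geq3/4$, it follows that for every $J$,
\begin{equation}\label{eq:mean}
\E(W_J)\leq\theta^J\Big(1+\sum_{j\geq1}3^{-j}\Big)\leq2\theta^J.
\end{equation}

Now let $N$ be large, and let $J$ be the largest integer with $x_J\leq N^{1/32}$. Then
\[
J=\frac{\log\log N}{\log A}+O(1).
\]
If $E$ is a union of classes modulo $M\leq N$, the proportion of $([1,N]\cap\Z)^s$ that lies in $E$ is $\Prob(E)+O(M/N)$. By \eqref{eq:terms} and \eqref{eq:mean},
\begin{equation}\label{eq:box}
\frac1{N^s}\sum_{\bn\in([1,N]\cap\Z)^s}W_J(\bn)\leq2\theta^J+O\Big(\frac{x_J^{16}}N\Big)\ll\theta^J.
\end{equation}

Define $\eta>0$ by $2^{-\eta}=\theta^{1/2}$. Each $j\leq J$ with $X_j(\bn)\neq0$ supplies a different prime counted by $\omega_N(f(\gamma(\bn)))$. So if $\omega_N(f(\gamma(\bn)))\leq\eta J$, then at most $\eta J$ of the factors $w_j(\bn)$ differ from $1$, and $W_J(\bn)\geq2^{-\eta J}=\theta^{J/2}$. By \eqref{eq:box}, there are $O(\theta^{J/2}N^s)$ such $\bn$ in the box. This proves \eqref{eq:main} for all sufficiently small $c>0$.\qed

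\subsection{Proof of Theorem~\ref{t:main}}
Condition (BI) holds by Lemma~\ref{l:BI}, so Theorem~\ref{t:sieve} applies with $K=\Q$.\qed

\subsection{Proof of Theorem~\ref{t:GRH}}
By Lemma~\ref{l:PB}(a), there is $m\geq1$ such that $f(\bt^m)=f_1(\bt)f_2(\bt)$ in $\overline K[\bt]$, with $f_1$ satisfying (PB). Choose $b_i$ with $b_i^m=a_i$. Let $L\supseteq K$ be a number field containing the $b_i$ and the coefficients of $f_1$ and $f_2$. After rescaling, $f_1\in\cO_L[\bt]$. The $b_i$ lie in $\cO_L$ and are neither zero nor roots of unity.

Put $\gamma'(\bn)=(b_1^{n_1},\ldots,b_r^{n_r})$. By \eqref{eq:EM} and a union bound, there is $I$ such that, for large $x$, at least $\pi(x)/2$ primes of $L$ of prime norm $p\leq x$ give every $b_i$ order at least $(p-1)/I$. At most $[L:\Q]$ of these primes lie above any one $p$. Hence $\gamma'$ satisfies (BI) over $L$, with index at most $I^r$, and Theorem~\ref{t:sieve} applies to $f_1$ and $\gamma'$.

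Finally, $f(\gamma(\bn))=f_1(\gamma'(\bn))f_2(\gamma'(\bn))$, and the last factor is integral outside a fixed finite set of primes. A prime of $L$ of prime norm $p$ lies above a prime of $K$ of norm $p$. Computing $\omega_N$ in $K$ on the left and in $L$ on the right, we conclude that
\[
\omega_N\big(f(\gamma(\bn))\big)\geq\omega_N\big(f_1(\gamma'(\bn))\big)-O(1).
\]
The theorem follows after decreasing $c$.\qed

\end{document}
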